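\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmbis}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\GG}{\mathbb G}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbf P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\m}{^{-1}}
\newcommand{\nest}{\sqsubseteq}
\newcommand{\pnest}{\sqsubset}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Sep}{Sep}

\begin{document}

\title{Canonical pieces and the isomorphism problem\\ for hierarchically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give an algorithm deciding whether two hierarchically hyperbolic groups are isomorphic, provided that their structures are weakly acylindrical and have cobounded product regions. The input consists of finite presentations and a bound on the constants of the structures. Torsion is allowed, and no colourability is assumed. We prove that two such groups which become isomorphic in a nonstandard model are isomorphic. The role of the canonical JSJ tree is played by a canonical family of subgroups, the pieces, which cut the group into sectors and may cross each other.
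\end{abstract}

{\small\tableofcontents}

\section{Introduction}

The isomorphism problem was solved for hyperbolic groups by Sela \cite{Se1}, Dahmani--Groves \cite{DGr} and Dahmani--Guirardel \cite{DGu}, and for large classes of relatively hyperbolic groups in \cite{DGr,DT}. These solutions rest on canonical splittings. An isomorphism between one-ended groups has to match their canonical JSJ trees, so one can compare vertex groups one at a time. The tree of cylinders of Guirardel and Levitt \cite{GL} is the general source of such trees.

This strategy stops when the group contains direct products which overlap. The splittings responsible for automorphisms then have large edge groups, and they cross. The natural setting for this situation is that of hierarchically hyperbolic groups \cite{BHS1,BHS2}. Sela studies their automorphisms by means of a higher rank JSJ decomposition, assuming colourability and weak acylindricity \cite{Se2,Se3}. For compact special groups, Fioravanti proved that $\mathrm{Out}(G)$ is finitely generated, by a non-constructive hierarchical shortening argument \cite{Fi}. Here we address the isomorphism problem.

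Call a hierarchically hyperbolic structure \emph{admissible} if the stabilizer of each unbounded domain acts coboundedly on the product region, and weakly acylindrically on the hyperbolic space (Definition \ref{dfn_adm}). Every admissible structure has a \emph{bound}: an integer which exceeds the geometric constants listed in Definition \ref{dfn_bound}.

\begin{thmbis}\label{thm_main}
There is an algorithm which takes as input finite presentations of two groups $G,H$, and an integer $E$ such that both groups have admissible hierarchically hyperbolic structures with bound $E$, and which decides whether $G$ and $H$ are isomorphic.
\end{thmbis}

Equivalently, the size of a shortest isomorphism is at most a computable function of $E$ and of the presentations. The following groups have admissible structures (Subsection \ref{sec_ex}):
\begin{itemize}
\item hyperbolic groups and mapping class groups;
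\item compact special groups, and more generally groups acting geometrically on a CAT(0) cube complex so that a finite index subgroup has a special quotient;
\item direct products and finite index subgroups of groups with admissible structures.
\end{itemize}

The theorem has two limitations. Irreducible lattices in products of trees are not covered. Also, $E$ is part of the input: a hyperbolicity constant can be computed from a presentation \cite{Pa}, but we do not prove the corresponding statement for $E$.

The algorithm searches in parallel for an isomorphism and for a proof that there is none. If both searches fail, the completeness theorem provides a nonstandard model in which the two presentations define the same group $\GG$. The groups $G$ and $H$ then sit in $\GG$ as the sets of elements of finite length for two generating sets. We call them \emph{forms} of $\GG$.

\begin{thmbis}\label{thm_forms}
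Any two forms of $\GG$ are related by an internal automorphism of $\GG$. In particular, they are isomorphic.
\end{thmbis}

To prove this, we group the domains into \emph{pieces}, and we show that pieces do not depend on the form. Each piece cuts $\GG$ into \emph{sectors}, which do depend on the form. We make the two systems of sectors agree, one orbit of pieces at a time and starting from the top. For each orbit, a shortening argument (or an arithmetic one) first corrects the stabilizer of a piece. Finitely many twists then remove the remaining discrepancy. Pieces behave like the cylinder vertices of a tree of cylinders: they are canonical, and they carry the twists. Unlike cylinders, two pieces may be orthogonal.

Several ideas come from elsewhere. Computable bounds are obtained from nonstandard models in \cite{DS}, following A.~Robinson. The shortening argument is due to Rips and Sela \cite{RS}. Running it along an invariant hierarchy, with a separate treatment of certain abelian subgroups, is the strategy of \cite{Fi}; the automorphisms of Section \ref{sec_lin} are close to the pseudo-twists of that paper. Lemma \ref{lem_white} is modelled on Whitehead's cut vertex lemma \cite{St}.

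Sections \ref{sec_prel} to \ref{sec_forms} set up admissible structures and forms, and reduce Theorem \ref{thm_main} to Theorem \ref{thm_forms}. Pieces are introduced in Section \ref{sec_pieces}. Section \ref{sec_constr} constructs the twists and proves Theorem \ref{thm_forms} from a statement about a single piece (Proposition \ref{prop_local}). That statement is proved in the last two sections.

\section{Preliminaries}\label{sec_prel}

Let $G$ have a finite generating set, with word metric $d$. We refer to \cite{BHS2} for the definition of a hierarchically hyperbolic group structure. It provides an index set with relations $\nest$ (nesting, written $\pnest$ if proper), $\perp$ (orthogonality) and $\pitchfork$ (transversality). It also provides hyperbolic spaces $\cC U$, coarsely Lipschitz and coarsely surjective maps $\pi_U:G\to\cC U$, and coarse points $\rho^V_U\in\cC U$ for $V\pnest U$ or $V\pitchfork U$. The group acts on these data, with finitely many orbits of indices. We write $d_U$ for distances between projections to $\cC U$, and we call $\pi_U(x)$ a \emph{coordinate} of $x$.

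A \emph{domain} will always be an index $U$ with $\cC U$ unbounded. We denote by $U^\perp$ the set of domains orthogonal to $U$, and by $N_U$ the stabilizer of $U$. Fix $\delta$ larger than the constants in the axioms and the diameters of the bounded $\cC U$, and such that the following hold \cite{BHS2}.
\begin{enumerate}
\item[(H1)] If $U\pitchfork V$, then $d_U(x,\rho^V_U)\le\delta$ or $d_V(x,\rho^U_V)\le\delta$. If $U,V$ are not transverse, then $\rho^U_W$ and $\rho^V_W$ are $\delta$-close whenever both are defined.
\item[(H2)] If $V\pnest U$ and $d_V(x,y)>\delta$, every geodesic from $\pi_U(x)$ to $\pi_U(y)$ passes $\delta$-close to $\rho^V_U$.
\item[(H3)] Given $U,x,y$, there are at most $\delta d_U(x,y)+\delta$ indices $T_i\pnest U$ such that every $V\pnest U$ with $d_V(x,y)>\delta$ is nested in some $T_i$.
\item[(H4)] Let the \emph{product region} $\PP_U$ be the set of $z$ such that $d_V(z,\rho^U_V)\le\delta$ whenever $\rho^U_V$ is defined. For $x,y\in G$ there is $z\in\PP_U$ with $d_V(z,x)\le\delta$ for $V\nest U$, and $d_V(z,y)\le\delta$ for $V\perp U$. When $x=y$, we call $z$ the \emph{gate} of $x$.
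\item[(H5)] Any three points have a median, each coordinate of which is $\delta$-close to a centre of the corresponding triangle.
\end{enumerate}
By (H1), if $U,V$ are not transverse, the gate on $\PP_U$ of a point of $\PP_V$ is uniformly close to $\PP_V$. We also use three general results.
\begin{itemize}
\item For every subgroup $R$, the maximal domains on which $R$ has unbounded projection are pairwise orthogonal \cite[Theorem 5.1]{PS}.
\item If $g$ has infinite order, the set $\mathrm{Big}(g)$ of domains on which $\langle g\rangle$ is unbounded is non-empty and pairwise orthogonal. A power of $g$ fixes these domains and is loxodromic on each of them, and the other projections of $\langle g\rangle$ are uniformly bounded. A finitely generated subgroup is virtually abelian or contains $F_2$ \cite{DHS}.
\item $G$ acts properly and coboundedly on an injective space \cite{HHP}. By \cite{La,De} there are therefore \emph{barycentre maps} $b:G^k\to G$. Up to errors independent of $k$, they are symmetric and equivariant, send $(x,\dots,x)$ to $x$, and are Lipschitz for the average distance $\frac1k\sum d(x_i,y_i)$. In particular, $G$ is semihyperbolic.
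\end{itemize}

\section{Admissible structures}\label{sec_adm}

\subsection{Definitions}

A domain $U$ is \emph{linear} if $\cC U$ is a quasi-line. If $U$ is non-linear, we denote by $K_U$ the kernel of the action of $N_U$ on $\partial\cC U$.

\begin{dfn}\label{dfn_adm}
The structure is \emph{admissible} if, for every domain $U$:
\begin{enumerate}
\item $N_U$ acts coboundedly on $\PP_U$;
\item if $U$ is non-linear, the action of $N_U$ on $\cC U$ is \emph{acylindrical modulo $K_U$}: for every $r$ there is $R$ such that the elements moving by at most $r$ two given points at distance $\ge R$ lie in at most $R$ cosets of $K_U$.
\end{enumerate}
\end{dfn}

The second condition is a form of Sela's weak acylindricity. The first implies that a ball meets finitely many product regions, and that $K_U$ moves points of $\cC U$ a uniformly bounded amount.

Let $[U]=\{V\nest U\mid V^\perp=U^\perp\}$. For $U$ non-linear, let $Z_U$ be the graph with vertex set $G$ in which $x,y$ are adjacent if $d_V(x,y)\le2\delta$ for all $V\in[U]$. This is a local version of the construction of \cite{ABD}.

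\begin{lem}\label{lem_adm}
In an admissible structure, no domain is properly nested in a linear one. There is a constant $C$ such that, for $U$ non-linear:
\begin{enumerate}
\item $K_U$ moves every point at most $C$ in $Z_U$, and $d_V(x,kx)\le C$ for $x\in G$, $k\in K_U$, $V\nest U$;
\item for $x,y\in\PP_U$, there is $k\in K_U$ with $d_V(kx,y)\le C$ for all $V\perp U$;
\item $Z_U$ is hyperbolic, and $N_U$ acts on it acylindrically modulo $K_U$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $V\pnest U$. By coboundedness, each $x\in\PP_U$ is uniformly close to a point $x'$ with $\pi_U(x')$ far from $\rho^V_U$. If $U$ is linear, apply this to three points which are very far apart in $\cC V$. Two of the new points lie on the same side of $\rho_U^V$, contradicting (H2). If $U$ is non-linear, (H2) gives $d_V(x',kx')\le\delta$ for $k\in K_U$. This bounds $d_V(x,kx)$ on $\PP_U$, hence everywhere by taking gates.

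The graph $Z_U$ is quasi-isometric to a factored space in the sense of \cite[Proposition 2.4]{BHS3}, whose unbounded domains are those of $[U]$. It thus satisfies a distance formula over $[U]$, and 1 follows. No two members of $[U]$ are orthogonal, so $Z_U$ is hyperbolic \cite[Corollary 2.16]{BHS4}.

Fix $x\in\PP_U$ and $r$, and let $B_r$ be the set of $n\in N_U$ with $d_V(x,nx)\le r$ for all $V\nest U$. For any fixed $x'\in\PP_U$ and $n\in B_r$, property (H4) gives a point in a fixed ball with the same $U$-coordinate as $nx'$. So the pair $(\pi_U(nx),\pi_U(nx'))$ takes finitely many values up to error $\delta$. Taking $d_U(x,x')$ large, we see that $B_r$ meets finitely many cosets of $K_U$. With (H4) and coboundedness, this proves 2.

It suffices to check acylindricity on $Z_U$ for points $x,y$ at a fixed large distance. By the distance formula, $d_V(x,y)$ is large for some $V\in[U]$, and exceeds a fixed threshold for boundedly many $V\in[U]$. Up to boundedly many cosets, the elements almost fixing $x$ and $y$ therefore fix $V$. Up to boundedly many more, they lie in $K_V$ if $V$ is non-linear. In both cases they move a point of $\PP_V$ boundedly in every domain nested in $U$, as no such domain is orthogonal to $V$. We conclude by the previous paragraph.
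\end{proof}

\begin{dfn}\label{dfn_bound}
Given a finite presentation of $G$, a \emph{bound} for an admissible structure is an integer $E\ge\delta,C$ such that:
\begin{enumerate}
\item the Dehn function is at most $En^2$, and there are at most $E$ orbits of domains;
\item $d(x,y)\le E\big(1+\sum d_V(x,y)\big)$, the sum being over those $V$ with $d_V(x,y)>\delta$;
\item orbits of $N_U$ are $E$-dense in $\PP_U$, and $\cC U$ is $E$-quasi-isometric to $\R$ if $U$ is linear;
\item each $Z_U$ is $\delta'$-hyperbolic with $1\le \delta'\le E$, and acylindricity holds in $Z_U$ with $r=1000\delta'$ and $R=E$;
\item the constants of the barycentre maps are at most $E$.
\end{enumerate}
\end{dfn}

\subsection{Examples}\label{sec_ex}

The one-domain structure of a hyperbolic group is admissible. So is the usual structure of a mapping class group: the stabilizer of a subsurface is cobounded on its product region, and acts on its curve graph through a mapping class group, to which \cite{Bo} applies.

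Suppose that $G$ acts geometrically on a CAT(0) cube complex, and that a finite index subgroup has special quotient. The minimal factor system is $G$-invariant and locally finite \cite{BHS1}. The stabilizer of a product region $F\times F^\perp$ is cocompact on it, and is virtually a product. It therefore acts properly on $F$ modulo the pointwise stabilizer of $F$, and \cite[Theorem 14.3]{BHS1} gives acylindricity.

Both conditions of Definition \ref{dfn_adm} pass to direct products and to finite index subgroups.

\section{Forms}\label{sec_forms}

Let $\mathsf T$ be a finite fragment of ZFC, large enough to prove the finitely many theorems and instances of induction that we apply inside its models. We work in an $\aleph_1$-saturated model of $\mathsf T$. Its objects are called \emph{internal}, and its ring of integers is denoted by $\Z^*$.

The word \emph{finite} always has its true meaning. For internal objects, the words \emph{bounded, virtually, commensurable, power, loxodromic} have their internal meaning. An internal set of finite integers is finite; we use this without comment to make finite bounds uniform.

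\begin{dfn}
Let $\GG$ be an internal group. Suppose that a finite presentation of a hierarchically hyperbolic group is internally a presentation of $\GG$, and that $\GG$ carries an internal admissible structure with finite bound $E$. The subgroup $G\subset\GG$ of elements of finite length, together with these data, is a \emph{form} of $\GG$.
\end{dfn}

Because of the bound on the Dehn function, $G$ is the group defined by the presentation. Internal automorphisms take forms to forms. Any homomorphism from $G$ to an internal group extends uniquely to an internal homomorphism on $\GG$.

\begin{proof}[Proof of Theorem \ref{thm_main} from Theorem \ref{thm_forms}]
Add to $\mathsf T$ the axiom that the two given presentations have admissible structures with bound $E$. By the reflection principle, this theory has a transitive model, so its arithmetical consequences are true. Search in parallel for an isomorphism, and for a proof in this theory that there is none.

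Suppose that there is no such proof. Then the groups are isomorphic in some model, which we replace by an $\aleph_1$-saturated ultrapower. Thus $G$ and $H$ are forms of the same group. By Theorem \ref{thm_forms}, the first search stops.
\end{proof}

Fix a form $G$. An internal subgroup $M$ is \emph{standard} if $M\cap G$ is finitely generated and generates $M$ internally. A domain $U$ is \emph{standard} if $\PP_U$ meets $G$. Every orbit contains standard domains, and they form one $G$-orbit by coboundedness. Similarly, if $U$ is standard, then $N_U$ has finitely many orbits of domains not transverse to $U$, and the standard domains in each of them form one non-empty orbit of $N_U\cap G$.

\begin{lem}\label{lem_finite}
Given $x,y\in\GG$, finitely many domains $V$ are maximal among those with $d_V(x,y)$ infinite. If there is none, $d(x,y)$ is finite.
\end{lem}

\begin{proof}
Apply (H3) repeatedly from the top, stopping at domains with $d_V(x,y)$ infinite. If there is no such domain, the sum in Definition \ref{dfn_bound} has finitely many terms.
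\end{proof}

The next lemma is the usual pigeonhole argument for centralizers (see \cite{AB}). An \emph{$r$-path} is an internal sequence with steps of length at most $r$.

\begin{lem}\label{lem_chain}
\begin{enumerate}
\item Let $M$ be an internal subgroup, $Y$ a finite union of cosets $Mg$, and $r$ finite. Any $r$-path in $Y$ starting at $1$ stays at finite distance from $M$. If every $g\in M$ is the end of such a path, finite when $g\in G$, then $M$ is standard.
\item The centralizer $Z(\Sigma)$ of a finite set $\Sigma\subset G$ is standard. If $y\m\Sigma y\subset G$, then $y$ is at finite distance from $Z(\Sigma)$.
\end{enumerate}
\end{lem}

\begin{proof}
If a path visits a coset twice, cut out the loop and translate the rest by an element of $M$. This bounds the distance to $M$ uniformly, and 1 follows. For 2, the points $y_j=b(1,\dots,1,y,\dots,y)$ form a path from $1$ to $y$, along which the tuple $y_j\m\Sigma y_j$ takes finitely many values.
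\end{proof}

\begin{lem}\label{lem_acyl}
Let $U$ be non-linear, and let $x,y\in Z_U$ be at infinite distance. Let $R\subset N_U$ be a subgroup, not necessarily internal, each element of which moves $x$ and $y$ by an infinitesimal fraction of their distance. Either the image of $R$ in $N_U/K_U$ has order at most $E$, or $R$ contains a loxodromic element $g$ and fixes both endpoints of its axis.
\end{lem}

\begin{proof}
Up to an error $10\delta'$, each element of $R$ acts as a translation on the middle third of $[x,y]$. Commutators and non-loxodromic elements thus move this segment by at most $1000\delta'$, and lie in at most $E$ cosets of $K_U$. If $g\in R$ is loxodromic and $h\in R$, two of the commutators $[g^k,h]$ agree modulo $K_U$. So $h$ commutes with a power of $g$ modulo $K_U$.
\end{proof}

Acylindricity also gives a non-infinitesimal lower bound for translation lengths of loxodromic elements on $Z_U$ \cite[Lemma 2.2]{Bo}.

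\section{Canonical pieces}\label{sec_pieces}

\subsection{The groups attached to a domain}

A domain is \emph{primary} if it does not belong to $[W]$ for another domain $W$. Define
\[
\St(U)=U^\perp,\ \ C_U=K_U\ \ \text{($U$ non-linear)},\qquad
\St(U)=U^\perp\cup\{U\},\ \ C_U=N_U\ \ \text{($U$ linear)}.
\]
If $U$ is standard, a point $x$ is at finite distance from $C_U$ if and only if $d_V(1,x)$ is finite for all $V\notin\St(U)$. By (H4) and Lemma \ref{lem_chain}, the groups $N_U$ and $C_U$ are standard. Being a coarse retract of $\GG$, the group $N_U$ has an internal presentation with finitely many generators in $G$ and finitely many relators of finite length. For any $U,V$,
\begin{equation}\label{eq_star}
\St(U)\subset\St(V)\iff C_U\text{ is virtually contained in }C_V.
\end{equation}

Let $R$ be an internal subgroup. For each maximal domain $V$ on which $R$ is unbounded, choose a primary $W$ with $V\in[W]$. Adapting the terminology of \cite{PS}, we call these $W$ the \emph{eyries} of $R$. They are pairwise orthogonal. There are finitely many choices, because $\PP_V$ is close to $\PP_W$. So the normalizer of $R$ virtually fixes each eyrie.

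An eyrie $W$ is \emph{non-elementary} if it is non-linear and $R\cap N_W$ acts non-elementarily on $Z_W$. By acylindricity, the centralizer of $R$ is then virtually contained in $K_W$.

For $U$ non-linear, define $P_U=Z(K_U)\cap N_U$. Suppose that $U$ is standard, and let $N_U^0$ be the group of $n\in N_U$ with $d_V(1,n)$ finite for all $V\perp U$. By Lemma \ref{lem_adm}, $N_U=K_UN_U^0$ and $K_U\cap N^0_U=K_U\cap G$. Elements of $N^0_U$ therefore conjugate the generators of $K_U$ into $G$. Applying this to representatives with uniformly finite orthogonal coordinates, we see that $P_UK_U$ has finite index in $N_U$. The same holds for the intersections of these three groups with $G$. In particular, $P_U$ contains $F_2$.

\begin{lem}\label{lem_lin}
Let $U$ be standard, primary and linear. Let $N$ be the stabilizer of $\St(U)$, and $L(U)$ the set of linear $V$ with $\St(U)\subset\St(V)$. The members of $L(U)$ are primary and pairwise orthogonal. There is a standard free abelian normal subgroup $A\subset N$ such that:
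\begin{enumerate}
\item $d_V(1,a)$ is finite for $a\in A$ and $V\notin L(U)$, and $A$ projects onto $\prod_{V\in L(U)}\cC V$ up to finite error;
\item $N$ acts on $A$ through a finite group, and $A$ has finite index in the \emph{FC-centre} of $N$, the set of elements centralized by $N$ virtually.
\end{enumerate}
\end{lem}

\begin{proof}
The domains on which $N_U$ is unbounded are those of $\St(U)$. So its eyries are the maximal members of $\St(U)$, the linear ones are those of $L(U)$, and $[N:N_U]$ is finite. Each eyrie has a finite $N$-orbit containing a standard domain, so it is standard.

Let $A'$ be the intersection of $N$ with the groups $K_W$, for $W$ a non-linear eyrie. By (H4) we may prescribe the coordinates in $L(U)$ and keep the others uniformly close to those of $1$. The points obtained are joined by paths, and they are uniformly close to $N$ and to each $K_W$. By Lemma \ref{lem_chain}, the group $A'$ is standard and satisfies 1. Now $A'\cap G$ has polynomial growth, so it has a characteristic free abelian subgroup of finite index. Let $A$ be generated internally by this subgroup; we may take it normal in $N$.

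Translation numbers embed a finite index subgroup of $A$ in a product of lines, which $N$ permutes up to sign. So $N$ acts on $A$ through a finite group. An element of the FC-centre moves points of $\PP_U$ a bounded amount, so it fixes each eyrie and its boundary, and belongs to $A'$.
\end{proof}

For $U$ primary and linear, let $P_U$ be generated by the $m$-th powers of the elements of the FC-centre of $N$. Here $m$ is a fixed, sufficiently divisible, finite integer. If $V\perp U$ is also primary and linear, then $L(V)\subset\St(U)$, so a finite index subgroup of $P_V$ lies in $N_U$ and centralizes $P_U$. We choose $m$ so that all these groups are free abelian and commute when the domains are orthogonal. When two forms are given, we use the same $m$ for both.

\begin{lem}\label{lem_eyrie}
\begin{enumerate}
\item If all members of $\mathrm{Big}(g)$ are primary and linear, then $g$ has a power in $B=\prod_{V\in \mathrm{Big}(g)}P_V$.
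\item An internal subgroup containing $F_2$ has a non-elementary eyrie.
\item Let $U$ be primary and non-linear, and let $K'\subset K_U$ be commensurable with $K_U$. Then $U$ is the only non-elementary eyrie of $Z(K')$, and $Z(K')\subset N_U$.
\end{enumerate}
\end{lem}

\begin{proof}
1. The members of $\bigcup L(V)$ are pairwise orthogonal. The translation vectors of $B$ span, so $B$ is cobounded on the product of these lines. A power $g^k$ centralizes $B$, and the other projections of $\langle B,g^k\rangle$ are uniformly bounded. So this group is commensurable with $B$.

2. Otherwise, the subgroup has a virtually cyclic image in $N_W/K_W$ for each non-linear eyrie $W$. Its intersection with these $K_W$ contains $F_2$. By 1, any two elements of this intersection have commuting powers, a contradiction.

3. Let $W$ be a non-elementary eyrie of $Z(K')$; there is one by 2. Then $K'$ is virtually in $K_W$, so $U^\perp\subset W^\perp$. In particular $W$ is not orthogonal to $U$. Since $Z(K')$ is unbounded on $U$, we get $U\nest W$. Hence $U\in[W]$ and $U=W$. This holds for any choice of eyries, so $Z(K')$ fixes $U$.
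\end{proof}

Let $U$ be primary and non-linear. By 3, it is determined by $U^\perp$, so eyries involve no choice. Moreover $P_U=Z(K_U)$ and $K_U=Z(P_U)$. If $U$ is standard, then $P_U$ and the centre of $K_U$ are standard by Lemma \ref{lem_chain}.

\subsection{Invariance}

\begin{dfn}
A \emph{non-linear piece} is a set $[U]$, with $U$ primary and non-linear. A \emph{linear piece} is a class of primary linear domains for the relation $\St(U)=\St(V)$.
\end{dfn}

Pieces partition the set of domains. We name a piece by a primary member $U$, and from now on $N_U$ denotes the stabilizer of the piece. It is the commensurator of $C_U$. We write $V\preceq U$ if $\St(U)\subset\St(V)$.

\emph{If $V\preceq U$, then $V\nest U$, or $V$ is linear and belongs to $\St(U)$.} Indeed, $V$ is nested in $U$ or orthogonal to it. For $U$ linear, this holds because $U\in\St(V)$. For $U$ non-linear, it holds because $P_V$ is virtually in $N_U$ by Lemma \ref{lem_eyrie}. If $V\perp U$, then $V\in\St(V)$, so $V$ is linear.

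It follows that $\prec$-chains have finite length. It also follows that two pieces are nested, or orthogonal, or \emph{transverse}, in the sense that all members of one are transverse to all members of the other.

\begin{prop}\label{prop_can}
Two forms $G,H$ of $\GG$ have the same pieces: there is an equivariant bijection which preserves linearity, the order $\preceq$, and the groups $N_U$, $K_U$, $P_U$.
\end{prop}

\begin{proof}
It suffices to match the commensurability classes of the groups $C_U$, type by type. The order is given by \eqref{eq_star}, and $K_U$ is the largest normal subgroup of $N_U$ in its commensurability class.

Let $U$ be a non-linear piece for $G$, and $W$ a non-elementary eyrie of $P_U$ for $H$. Then $K_U$ is virtually in $K_W$, so $P_W\subset N_U$ by Lemma \ref{lem_eyrie}. The group $P_W\cap K_U$ is virtually abelian, while $P_W$ contains $F_2$ and is normalized by $P_U$ virtually. So $P_W$ acts non-elementarily on $Z_U$. Thus $U$ is a non-elementary eyrie of $P_W$, and $K_W$ is virtually in $K_U$.

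Let now $U$ be linear. We claim that the $H$-eyries of $P_U$ are linear. Suppose that $W$ is a non-linear one, which we may view as a piece for both forms. After passing to a commensurable subgroup, $P_U$ has an infinite cyclic image in $N_W/K_W$, loxodromic for $H$. For $G$, it is therefore unbounded on some $V\in L(U)$ with $V\pnest W$. Then $P_V$, which is virtually in $P_U$, also has $W$ as an $H$-eyrie. So $N_V$ virtually fixes $W$, with a virtually cyclic image in $N_W/K_W$. Since $V$ is primary, there is $V'\perp V$ which is not orthogonal to $W$. As $N_V$ is unbounded on $V'$, we have $V'\nest W$. But $N_V$ projects coarsely onto $\cC V\times\cC V'$, and a cyclic extension of a subgroup of $K_W$ cannot. This proves the claim.

Each $H$-eyrie $W$ of $P_U$ is virtually fixed by $N_U$. By Lemma \ref{lem_eyrie}, $P_U$ is virtually contained in the abelian group $\prod P_W$, so some $P_W$ is unbounded on $U$. By the claim with the roles reversed, $U$ is a $G$-eyrie of $P_W$. Hence $N_W$ is virtually in $N_U$.
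\end{proof}

\subsection{Sectors}

A piece $U$ \emph{separates} $x$ and $y$ if $d_V(x,y)$ is infinite for some member $V$ of $U$. The classes of non-separated points are the \emph{$U$-sectors}. If $W$ is transverse to $U$, or $U\pnest W$, then $\PP_U$ lies in a single $W$-sector, denoted by $\sigma_W(U)$. A point is at finite distance from $\PP_U$ if and only if it lies in all these sectors.

\begin{lem}\label{lem_sect}
\begin{enumerate}
\item If $U,W$ are transverse, then $\GG=\sigma_W(U)\cup\sigma_U(W)$. If $U,V$ are not transverse, then $\sigma_W(U)=\sigma_W(V)$ when both are defined.
\item If $U$ separates $x,y$ and $W$ does not, then $x\in\sigma_W(U)$ when this sector is defined.
\item $P_U$ and its finite index subgroups act transitively on the set of $U$-sectors.
\item If $x\in\PP_U$ and $p\in P_U$, every piece separating $x$ and $px$ is $\preceq U$.
\item Two distinct pieces $U,W$ in the same orbit are orthogonal or transverse. They are orthogonal if and only if $P_U$ and $P_W$ commute. In this case, $P_W$ fixes $U$ and preserves every $U$-sector.
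\end{enumerate}
\end{lem}

\begin{proof}
Assertions 1 and 2 follow from (H1) and (H2), and 3 from coboundedness.

For 4, we may assume that $U$ is standard and $x=1$, and by Lemma \ref{lem_lin} that $U$ is non-linear. Let $V\perp U$ be maximal with $d_V(1,p)$ infinite, and let $W$ be its piece. Elements of $K_U\cap G$ move $1$ and $p$ a finite distance, so they permute the finitely many such $V$. A standard finite index subgroup $K'\subset K_U$ thus fixes $W$.

Suppose that $W$ is non-linear. By Lemma \ref{lem_acyl}, the image of $K'\cap G$ in $N_W/K_W$ lies in a virtually cyclic internal group, hence so does that of $K'$. This is impossible, as $K'$ projects coarsely onto $\cC W$. So $W$ is linear, and $W\preceq U$ by \eqref{eq_star}.

In 5, nesting is excluded because $\prec$-chains are finite. If $U,W$ are orthogonal and non-linear, then $P_U$ is virtually in $K_W$ by 4. So $P_W$ centralizes $P_U$ virtually, and lies in $K_U$. If they are orthogonal and linear, $P_W$ commutes with the transitive group $P_U$, and preserves one $U$-sector by 4. It therefore preserves them all. If they are transverse, $P_W$ is unbounded on $W$, whereas $Z(P_U)\subset N_U$ is not.
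\end{proof}

For transverse pieces $W,W'$ which both separate $x$ and $y$, write $W<W'$ if $x\in\sigma_{W'}(W)$, or equivalently $y\in\sigma_W(W')$. This is a partial order. Indeed, if $W<W'<W''$, then $\sigma_{W'}(W)\ne\sigma_{W'}(W'')$. So $W$ and $W''$ are transverse, and $\PP_W$ lies in $\sigma_{W''}(W')$, which contains $x$.

\section{The basic construction}\label{sec_constr}

\subsection{Interpolating between a form and $\GG$}

A set $\cU$ of pieces is \emph{closed} if it is $\GG$-invariant and stable under passing to $\preceq$-smaller pieces. Let $G_\cU$ be the group of those $g\in\GG$ such that every piece separating $1$ and $g$ belongs to $\cU$. Thus $G_\emptyset=G$, and $G_\cU=\GG$ if $\cU$ contains all pieces.

\begin{lem}\label{lem_gen}
$G_\cU$ is generated by $G$ and the groups $P_V$, for $V\in\cU$ standard. If $U$ is a standard piece, $N_U\cap G_\cU$ is generated by $N_U\cap G$ and the groups $N_U\cap P_V$, for $V\in\cU$ standard and nested in $U$ or orthogonal to it. For such $V$, the index of $N_U\cap P_V$ in $P_V$ is finite.
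\end{lem}

\begin{proof}
These groups lie in $G_\cU$, and the index is finite, by Lemma \ref{lem_sect}(4). Let $g\in G_\cU\setminus G$. By Lemma \ref{lem_finite}, finitely many pieces are $\nest$-maximal among those separating $1$ and $g$. Let $V$ be minimal for $<$ among them.

We claim that $V$ is standard. Otherwise $1\notin\sigma_W(V)$ for some $W$. By Lemma \ref{lem_sect}(2), $W$ separates $1$ and $g$, so $W$ is transverse to $V$ and $W<V$. A maximal separating piece $W'$ containing $W$ is transverse to $V$, and $\sigma_V(W')=\sigma_V(W)$. So $W'<V$, a contradiction.

Choose $p\in P_V$ in the $V$-sector of $g$, with $p\in N_U$ if $g\in N_U$. Passing from the pair $(1,g)$ to $(p,g)$ replaces $V$ by finitely many maximal separating pieces $\prec V$. We conclude by induction on the multiset of $\prec$-heights of the maximal separating pieces.
\end{proof}

For the rest of this section, fix a non-empty closed set $\cU'$ and a maximal orbit $\cO\subset\cU'$. Let $\cU=\cU'\setminus\cO$. Fix a standard $U\in\cO$, and write $N=N_U$, $P=P_U$. For $x,y\in G_{\cU'}$, the set $\Sep(x,y)$ of pieces of $\cO$ separating $x$ and $y$ is finite, since these pieces are maximal.

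\begin{lem}\label{lem_gallery}
Let $g\in G_{\cU'}$, and list $\Sep(1,g)$ as $W_1,\dots,W_r$ compatibly with $<$. There is a \emph{gallery} $g_0=1$, $g_i=p_ig_{i-1}$, with $p_i\in P_{W_i}$ and $g_r\in gG_\cU$, such that $W_i\in g_{i-1}G_\cU\cdot U$ and $\Sep(g_{i-1},g_i)=\{W_i\}$. Moreover $\Sep(g_{i-1},pg_{i-1})\subset\{W_i\}$ for all $p\in P_{W_i}$.
\end{lem}

\begin{proof}
Let $x$ be the gate of $1$ on $\PP_{W_1}$. A piece $V\notin\cU$ separating $1$ and $x$ would separate $1$ and $g$ by Lemma \ref{lem_sect}(2). It would then belong to $\cO$ and precede $W_1$. So $x\in G_\cU$, and $x\m W_1$ is standard. Choose $p_1\in P_{W_1}$ in the $W_1$-sector of $g$, apply Lemma \ref{lem_sect}(4), and iterate.
\end{proof}

\subsection{Twists}

Let $H$ be a second form, with $G_{\cU'}=H_{\cU'}$. Call this group $\Gamma$. In this subsection and the next, \emph{standard} refers to $G$, while sectors, product regions and $\Sep$ refer to $H$ unless stated otherwise. Let $V_0=U,V_1,\dots,V_l$ represent the $G$-orbits of standard pieces in $\cU'$.

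\begin{lem}
Each $\PP_{V_j}$ contains a point $y_j\in\Gamma$.
\end{lem}

\begin{proof}
Let $y$ be the gate of $1$ on $\PP_V$, where $V=V_j$. Suppose that some piece outside $\cU'$ separates $1$ and $y$. Since $P_V\subset\Gamma$, this group moves neither $1$ nor $y$ across such a piece. So it permutes the maximal ones, and a finite index subgroup $P'$ fixes one of them, say $W$.

As $P'$ is unbounded on $V$, the piece $W$ is not transverse to $V$. So $V\pnest W$. Now $P'$ has bounded orbits in $Z_W$ and preserves two $W$-sectors. By Lemma \ref{lem_acyl} it has finite image in $N_W/K_W$, so it is bounded on $V$, a contradiction. We have used that points in the same sector are at finite distance in $Z_W$, which follows from Lemma \ref{lem_gen}.
\end{proof}

Let $A$ be $G$ or $G_\cU$, and let $Y=A\cup Ay_0\cup\dots\cup Ay_l$. A \emph{twisting datum} consists of an internal automorphism $\alpha$ of $N$ which induces the identity on $N/P$, and a map $\eta:Y\to P$, constant on each $U$-sector, such that
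\[
\eta(ny)=\alpha(n)\,\eta(y)\,n\m\qquad(n\in N\cap A,\ y\in Y).
\]
For $W=aU$ with $a\in A$, and $x,y\in Y$, the element
\[
c_W(x,y)=a\,\eta(a\m x)\m\,\eta(a\m y)\,a\m\in P_W
\]
does not depend on $a$. Set $c_W=1$ if $W\notin A\cdot U$. Let $c(x,y)$ be the product of the $c_W(x,y)$ over $\Sep(x,y)$, in an order compatible with $<$. It is well defined, because incomparable pieces are orthogonal and their factors commute.

\begin{prop}\label{prop_twist}
There is an internal automorphism $\psi$ of $\GG$ with $\psi(a)=c(1,a)a$ for $a\in A$. It preserves $\Gamma$ and each orbit in $\cU'$. For $j\ge1$, it acts on $P_{V_j}$ as conjugation by $c(1,y_j)$. Setting $\gamma=c(1,y_0)\eta(y_0)\m$, we have
\begin{equation}\label{eq_psi}
\psi(n)=\gamma\,o_n\,\alpha(n)\,\gamma\m\qquad(n\in N\cap A),
\end{equation}
where $o_n\in N$ preserves every $U$-sector, and $o_n=1$ for $n\in P$.
\end{prop}

\begin{proof}
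We first show that $c(x,y)c(y,z)=c(x,z)$. Say that a piece has \emph{type $x$} if it separates $x$ from $y$, but not $y$ from $z$. Suppose that $W'$ has type $x$, and $W<W'$ in $\Sep(x,y)$. Then $y,z\notin\sigma_{W'}(W)$, so $y,z\in\sigma_W(W')$, and $W$ has type $x$. Pieces of type $x$ thus form an initial segment of $\Sep(x,y)$ and of $\Sep(x,z)$, with the same order and the same factors. Let $c_x$ be their product.

Pieces for which $x,y,z$ lie in three sectors are pairwise orthogonal by Lemma \ref{lem_sect}(1). So the product $c_0(x,y)$ of their factors satisfies the cocycle identity. As $c(x,y)=c_x\,c_0(x,y)\,c_y\m$, so does $c$.

Since $c(ax,ay)=a\,c(x,y)\,a\m$, the map $\psi:A\to\Gamma$ is a homomorphism, and
\[
\psi(a)=c(1,y)\,c(y,ay)\,a\,c(1,y)\m\qquad(y\in Y).
\]
Taking $y=y_j$ with $j\ge1$ shows that $\psi$ is the announced conjugation on $P_{V_j}\cap A$. For $n\in N\cap A$, the set $\Sep(y_0,ny_0)$ consists of pieces equal or orthogonal to $U$, and only $U$ can occur if $n\in P$. This gives \eqref{eq_psi}.

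Extend $\psi_{|G}$ internally. The groups $P_{V_j}$ are standard, so the extension is given on them by the same formulas. By Lemma \ref{lem_gen}, it agrees with $\psi$ on $A$ and maps $\Gamma$ into itself.

There remains to find an inverse. Let $c',\psi'$ be defined by the twisting datum $\alpha'=\alpha\m$, $\eta'=\alpha\m(\eta)\m$. Fix $g\in G$, with $\Sep(1,g)=\{W_1,\dots,W_r\}$ and factors $c_i$, $c'_i$. Let $v_i=c'_1\cdots c'_i$.

Suppose that $W_i=aU$ with $a\in A$. The pieces $W<W_i$ are exactly the pieces of $\Sep(1,ay_0)$ transverse to $W_i$. By Lemma \ref{lem_sect}(1), they form an initial segment of $\Sep(1,ay_0)$ and of $\{W_1,\dots,W_{i-1}\}$, with the same factors. Let $u$ be the product of these factors for $c'$. Modulo right multiplication by the centralizer of $P_{W_i}$, we have $v_{i-1}=u$ and $c'(1,ay_0)=u\,c'_{W_i}(1,ay_0)$. By \eqref{eq_psi}, for $p\in P$, the element $\psi'(apa\m)$ is therefore the conjugate of $\alpha\m(p)$ by $u\,a\,\eta'(a\m)\m$. Taking $p=\eta(a\m)\m\eta(a\m g)$, we get
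\[
\psi'(c_i)=u\,c_i'^{-1}\,u\m=v_{i-1}v_i\m .
\]
The equality $\psi'(c_i)=v_{i-1}v_i\m$ is trivial if $W_i\notin A\cdot U$. Hence $\psi'\psi(g)=v_r\m v_r\,g=g$. By symmetry, $\psi'=\psi\m$.
\end{proof}

\subsection{Proof of Theorem \ref{thm_forms}}

The following proposition is proved in Sections \ref{sec_nonlin} and \ref{sec_lin}. All sectors in it are $U$-sectors for $H$.

\begin{prop}\label{prop_local}
\begin{enumerate}
\item Let $R_1,\dots,R_k$ be the stabilizers in $N\cap G$ of finitely many sectors. Assume that $N\cap P_V\cap G$ is conjugate in $N\cap G$ into some $R_i$, for each standard $V\prec U$. Then $N$ has an internal automorphism $\alpha$, trivial on $N/P$ and equal on each $R_i$ to conjugation by some $p_i\in P$, such that $\alpha(N\cap G)$ preserves a sector.
\item If $N\cap G$ preserves a sector $\sigma$, then so does $N\cap G_\cU$, and any $p\in P$ which preserves $\sigma$ belongs to $G_\cU$.
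\item If a subgroup $R\subset N$ preserves two sectors $\sigma,\sigma'$, there is $z\in P$ which centralizes $R$ and sends $\sigma'$ to $\sigma$.
\end{enumerate}
\end{prop}

\begin{lem}\label{lem_white}
Let $A=G_\cU$. If $Y$ lies in a single $U$-sector, then $G_\cU=H_\cU$.
\end{lem}

\begin{proof}
Let $g\in\Gamma$, and take a gallery $g_0,\dots,g_r$ \emph{for the form $G$}, with pieces $W_i=g_{i-1}a_iU$ and $a_i\in A$. Orthogonality in $\cO$ is the same for both forms by Lemma \ref{lem_sect}(5). The points $w_i=g_{i-1}a_iy_0\in g_{i-1}Y$ and $p_iw_i\in g_iY$ lie in $\PP_{W_i}$. By Lemma \ref{lem_sect}(4) and Proposition \ref{prop_local}(2), $\Sep(w_i,p_iw_i)=\{W_i\}$.

We claim that no $W_i$ separates two points of a set $g_jY$. We argue by induction on the number of steps lying between step $i$ and $g_j$. Assume $j\ge i$, the other case being symmetric. If $W_{i+1},\dots,W_j$ are all orthogonal to $W_i$, then $p_i,\dots,p_j$ fix $W_i$. So $W_i\in g_jA\cdot U$, and the hypothesis applies.

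Otherwise, let $W_k$ be transverse to $W_i$, with $i<k\le j$. By induction, each of $g_iY,\dots,g_jY$ lies in one $W_k$-sector, and this sector changes exactly at step $k$. The first set meets $\PP_{W_i}$, so $g_jY$ is disjoint from $\sigma_{W_k}(W_i)$. It is therefore contained in $\sigma_{W_i}(W_k)$. This proves the claim.

It follows that each $W_i$ separates $1$ and $g$ for $H$. So $H_\cU\subset G_\cU$. Conversely, suppose that $W\in\Sep(1,a)$ with $a\in A$. By Lemma \ref{lem_gallery} for $H$, and since $y_0\in\Gamma$, we have $W\in\Gamma\cdot U$. So $W$ occurs in a gallery for $G$. By the claim it does not separate points of $g_0Y\supset A$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_forms}]
There are finitely many orbits of pieces. So it suffices to show that, if $G_{\cU'}=H_{\cU'}$, we can change $G$ by an internal automorphism so as to get $G_\cU=H_\cU$.

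\emph{Step 1: we arrange that $N\cap G$ preserves a $U$-sector.} Take $A=G$. The set $Y$ is connected by the translates of finitely many pairs $(1,s)$ and $(1,y_j)$, where $s$ is a generator of $G$. Each pair is separated by finitely many pieces of $\cO$. So the $U$-sectors meeting $Y$ form finitely many orbits under $N\cap G$. Let $\sigma_i$ be representatives, with stabilizers $R_i$.

A standard $V\prec U$ equals $gV_j$ with $g\in G$ and $j\ge1$, and $N\cap P_V$ preserves the sector of $gy_j$. Proposition \ref{prop_local}(1) thus provides $\alpha$ and the $p_i$. Define $\eta=\alpha(n)p_in\m$ on $n\sigma_i$, for $n\in N\cap G$. This is a twisting datum. By \eqref{eq_psi}, we achieve our goal by replacing $G$ with $\psi(G)$ and $U$ with $\gamma U$.

\emph{Step 2.} Take $A=G_\cU$. We argue by induction on
\[
\sum_s|\Sep(1,s)|+\sum_j|\Sep(1,y_j)|.
\]
By Lemma \ref{lem_white}, we may assume that $U$ separates two points of $Y$. By Lemma \ref{lem_gen}, $Y$ is connected by the translates of the pairs $(1,s)$, $(1,y_j)$, and $(y_j,py_j)$ with $j\ge1$ and $p\in P_{V_j}$. No piece of $\cO$ separates a pair of the last kind. So a piece of $A\cdot U$ is counted in the sum.

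Let $\sigma_0$ be a sector preserved by $N\cap G$, hence by $N\cap A$. Proposition \ref{prop_local}(3) gives, for each sector $\sigma$, an element $\eta(\sigma)\in P$ which sends $\sigma$ to $\sigma_0$ and centralizes the stabilizer of $\sigma$ in $N\cap A$. We may therefore choose $\eta$ equivariantly. We get a twisting datum with $\alpha=\mathrm{id}$. Replace $G,U,s,y_j$ by $\psi(G)$, $\gamma U$, $c(1,s)s$, $c(1,y_j)y_j$. By Proposition \ref{prop_twist}, the new points lie in the new product regions, and the conclusion of Step 1 still holds.

Let $g$ be $s$ or $y_j$. Take a gallery $g_i$ for $H$ from $1$ to $g$, with factors $c_i=c_{W_i}(1,g)$. The points $c_1\cdots c_i\,g_i$ lead from $1$ to $c(1,g)gH_\cU$. The $i$-th step is a translate of $(g_{i-1},c_ip_ig_{i-1})$, so it crosses at most one piece of $\cO$. If $W_i\in A\cdot U$, it crosses none, because $c_i$ sends the $W_i$-sector of $g$ to that of $1$. The sum has decreased.
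\end{proof}

\section{Non-linear pieces}\label{sec_nonlin}

We prove Proposition \ref{prop_local} for $U$ non-linear. Conjugating $H$ does not change its sectors, so we assume that $U$ is standard for both forms. We speak of $G$-sectors and $H$-sectors; they are the classes of points at finite distance in the two graphs $Z_U$.

Let $K=K_U$ and $\Lambda=N/K$. Let $\Lambda_G$ be the image of $N\cap G$, and $\hat\Lambda_G$ the stabilizer of the $G$-sector of $1$. Define $\Lambda_H$ and $\hat\Lambda_H$ similarly. A \emph{lower group} is the image in $\Lambda$ of $N\cap P_V$, for a piece $V\pnest U$. These are the images of the groups $N\cap P_V$, with $V\prec U$, which are not virtually trivial. So they do not depend on the form. Each of them has an orbit of finite diameter in both graphs.

\subsection{Centralizers}

For a finite subgroup $F\subset\Lambda$, let $\tilde F\subset N$ be its preimage.

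\begin{lem}\label{lem_states}
\begin{enumerate}
\item Modulo conjugation by $K$, finitely many conjugation maps $\tilde F\to N$ induce a given map $F\to\Lambda$.
\item If $t\in N$ normalizes $\tilde F$, the internal group generated by $\tilde F$ and $t$ has a central element which is a finite non-zero power of $t$ modulo $\tilde F$.
\end{enumerate}
\end{lem}

\begin{proof}
The outer action of $N$ on $K$ has finite image. Two maps which agree on $K$ and modulo $K$ differ by a cocycle with values in the centre of $K$. The corresponding group $H^1(F,\cdot)$ is finite, since this centre is standard. This proves 1. It gives a finite $q>0$ and $z_0\in Kt^q$ centralizing $\tilde F$. Then $\prod_{0\le j<q}t^jz_0t^{-j}$ is central.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_local}(3)]
We use the form $H$, and assume $\sigma\ne\sigma'$. Suppose first that $R$ contains a loxodromic element. By Lemma \ref{lem_acyl}, $R$ lies in the stabilizer of the two ends of its axis. By Lemma \ref{lem_states}(2), this stabilizer has a central loxodromic element of finite translation length, which belongs to $Z(K)=P$. Both sectors meet the axis, so an internal power of this element sends $\sigma'$ to $\sigma$.

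Otherwise, the image $F$ of $R$ is finite. Lift its elements to $f_1,\dots,f_q\in N_U^0$, and choose $x\in\sigma\cap N^0_U$. Each $f_j$ permutes the points $f_ix$ up to finite error, so it moves their barycentre $b$ a finite distance. Define $x_1=f_1x$, and let $x_{i+1}$ be the median of $b,x_i,f_{i+1}x$. Up to finite error, each coordinate of $x_q$ is the projection of that of $b$ to the convex hull of those of the $f_ix$. So $x_q$ is moved a finite distance by each $f_j$, and is at finite distance from some $y\in\sigma\cap N_U^0$.

Let $\Sigma$ consist of the $f_i$ and the generators of $K$. Then $y\m\Sigma y\subset H$. Construct $y'\in\sigma'$ in the same way. By Lemma \ref{lem_chain}, some $z\in Z(\Sigma)=Z(\tilde F)$ sends $y'$ to a point at finite distance from $y$.
\end{proof}

Since $y\m Z(\tilde F)y$ is standard, we record for later use:
\begin{itemize}
\item[$(*)$] if a finite group $F$ preserves two $H$-sectors, they are joined by a path $(y_j)$ in $N$ along which $y_j\m y_{j+1}$ takes finitely many values in $H$, and $y_j\m fy_j\in\Lambda_H$ is constant for each $f\in F$.
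\end{itemize}

\subsection{Shortening}

By Lemma \ref{lem_gen}, $\hat\Lambda_G$ is generated by $\Lambda_G$ and finitely many lower groups $Q_j$, each generated internally by a finite subset of $\Lambda_G$. Every lower group is conjugate to some $Q_j$. A subgroup $L$ is \emph{$G$-adapted} if it is generated by $\Lambda_G$ and finitely generated subgroups $\Sigma_j\subset Q_j$ which contain these finite subsets. Any finite subset of $\hat\Lambda_G$ lies in an adapted subgroup.

\begin{lem}\label{lem_ext}
Let $L$ be adapted. An automorphism of $L$ which is a conjugation on each $\Sigma_j$ extends to an internal automorphism of $\Lambda$. A splitting of $L$ relative to the $\Sigma_j$, with finitely generated edge groups, extends to an internal splitting of $\Lambda$ over the same graph, whose groups are generated internally by those of $L$.
\end{lem}

\begin{proof}
Let $\varphi$ be a homomorphism from $L$ to an internal group, which agrees on each $\Sigma_j$ with an internal homomorphism defined on $Q_j$. As $\Lambda$ has a presentation of finite size, $\varphi_{|\Lambda_G}$ extends internally. The extension agrees with the given map on $Q_j$, hence with $\varphi$ on $L$. Apply this to an automorphism and its inverse. For a splitting, apply it to the map from $L$ to the fundamental group $\Pi$ of the internal graph of groups. We get an inverse of $\Pi\to\Lambda$.
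\end{proof}

Let $\cH$ be a finite family of subgroups of $L$, such that each $\Sigma_j$ is conjugate into a member of $\cH$. By Linnell's accessibility \cite{Li}, $L$ has a \emph{Stallings decomposition} relative to $\cH$. This is a reduced splitting relative to $\cH$, with edge groups of order at most $E$, whose vertex groups $L_i$ have no non-trivial splitting of this kind.

Consider a splitting of $L$ relative to $\cH$ with finite or two-ended edge groups. Let $O$ be a vertex group which is a finite extension of a $2$-orbifold group, and whose incident edge groups $B_j$ are finite or peripheral. Among the $B_j$ we include finite or peripheral groups containing the members of $\cH$ conjugate into $O$. The \emph{modular group} of $O$ consists of the tuples $(\varphi;q_j)$, where $\varphi\in\mathrm{Aut}(O)$ is conjugation by $q_j$ on $B_j$. Each tuple defines an automorphism of $L$, hence of $\Lambda$.

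An internal group $\cG$ of automorphisms of $\Lambda$ is \emph{large} if its elements are conjugations on each member of $\cH$ and if, for every such splitting, it contains:
\begin{itemize}
\item a finite index subgroup of each modular group;
\item a Dehn twist by a central element of infinite order, for each edge group with infinite centre.
\end{itemize}
By Lemma \ref{lem_ext}, if the members of $\cH$ are finitely generated, the group of all internal automorphisms which are conjugations on them is large.

\begin{prop}\label{prop_short}
Let $L$ be $G$-adapted, and let $\cG$ be large. If each member of $\cH$ preserves an $H$-sector, there is $\alpha\in\cG$ such that each $\alpha(L_i)$ preserves an $H$-sector. The same holds with $G$ and $H$ exchanged.
\end{prop}

\begin{proof}
Let $Z$ be the graph $Z_U$ for $H$, and $S_i$ a finite generating set of $L_i$. Write $\|S\|=\min_{x\in Z}\sum_{s\in S}d(x,sx)$, where $d(x,sx)$ is the maximum over the lifts of $s$. By internal induction, some $\alpha\in\cG$ minimizes $\sum_i\|\alpha(S_i)\|$. Suppose that $\lambda=\|\alpha(S_i)\|$ is infinite, and attained at $x$.

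Divide the metric by $\lambda$, keep the points at finite distance from $x$, and identify those at infinitesimal distance. By saturation, we get an $\R$-tree. The group $L_i$ acts on it through $\alpha$, without a fixed point. Let $T$ be the minimal subtree. It contains $x$, which minimizes the displacement.

\emph{Stabilizers.} An element $g\in L_i$ which is loxodromic on $Z$ has no power normalizing a lower group, by acylindricity. So, for the form $G$, the set $\mathrm{Big}(g)$ meets $[U]$, and $g$ is also loxodromic on the graph $Z_U$ of $G$. As translation lengths are bounded below and $L_i\subset\hat\Lambda_G$, the stabilizer of the axis of $g$ in $L_i$ is two-ended.

By Lemma \ref{lem_acyl}, an arc stabilizer has order at most $E$, or contains a loxodromic $g$ and fixes the ends of its axis. In the second case, it is two-ended, and it fixes the whole limit of this axis, which is the fixed set of $g$. So stabilizers of tripods and of unstable arcs have order at most $E$, and the ascending chain condition holds. The commutator argument of Lemma \ref{lem_acyl} shows that no subgroup acts on a line with dense orbits.

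Let $R\subset L_i$ be conjugate to a member of $\cH$. Its elements have finite translation length on $Z$, so they are elliptic in $T$. If $R$ had no fixed point, it would be an increasing union of stabilizers of rays, hence finitely generated, a contradiction. So $R$ is elliptic.

We now apply \cite[Theorem 5.1]{Gu}. It says that either $L_i$ splits relative to these subgroups over the stabilizer of a tripod or of an unstable arc, or $T$ is a graph of simplicial, axial and Seifert type actions. The first case, and axial components, have been excluded. In each remaining case we find an element of $\cG$ which decreases $\|\alpha(S_i)\|$ and is a conjugation on the other $L_j$. This is a contradiction.

\emph{Suppose that there is a component of Seifert type}, with group $O$. Let $x_j$ be its marked points, with stabilizers $B_j$. Given a finite set $\Omega\subset O$ and $\varepsilon>0$, there is a modular element for which all points $\varphi(g)q_jx_j$, with $g\in\Omega$, are $\varepsilon$-close (\cite[\S5]{RS}, and \cite[\S4.2]{RW} in the presence of torsion). Enlarging $\Omega$ by its images under coset representatives, we may take this element in any finite index subgroup. For $\Omega$ large and $\varepsilon$ small, it almost removes the parts of the segments $[x,sx]$ which lie in translates of the component. So it shortens.

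\emph{Suppose that $T$ is simplicial.} Subdivide so that $x$ is a vertex, and let $e=[a,b]$ be an edge. Its stabilizer is infinite, with infinite centre. Let $D\in\cG$ be the twist by a central loxodromic element $z$. As $z$ has infinitesimal rescaled translation length, some internal power $z^k$ sends $b$ to $a$. For $s\in S_i$, let $z_1,\dots,z_r$ be the conjugates of $z^{\pm1}$ associated to the oriented translates of $e$ met along $[x,sx]$. Then $D^k(s)=z_1^k\cdots z_r^ks$, by internal induction on $k$. Each $z_j^k$ removes one translate of $e$ from the path, so $D^k$ shortens.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_local}(2)]
Conjugating $H$ by an element of $N$, we may assume that $\sigma$ contains $1$, so that $\Lambda_G\subset\hat\Lambda_H$. It suffices to show $\hat\Lambda_G=\hat\Lambda_H$.

Each $Q_j$ preserves an $H$-sector. The infinite elliptic group $Q_j\cap\Lambda_G$ preserves only one, by Lemma \ref{lem_acyl}. So $Q_j$ preserves $\sigma$, and $\hat\Lambda_G\subset\hat\Lambda_H$.

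Let $L$ be $H$-adapted and contain $\Lambda_G$. Let $\cH$ consist of $\Lambda_G$ and the groups $\Sigma_j$ of $L$. Since $\Lambda_G$ generates $\Lambda$ internally, the Stallings decomposition is trivial by Lemma \ref{lem_ext}. For the same reason, the automorphism given by Proposition \ref{prop_short} is inner. So $L$ preserves a $G$-sector. By Lemma \ref{lem_acyl}, $\Lambda_G$ preserves only the $G$-sector of $1$, as $\Lambda$ is not virtually cyclic. Thus $\Lambda_H\subset\hat\Lambda_G$, and we conclude by symmetry.
\end{proof}

\subsection{Proof of Proposition \ref{prop_local}(1)}

An automorphism of $N$ which is the identity on $K$ is trivial on $N/P$. If it is a conjugation on $R_i\supset K\cap G$, the conjugator lies in $P$. So we look for $\alpha$ which is the identity on $K$ and a conjugation on each $R_i$.

Take $L=\Lambda_G$, and let $\cH$ consist of the images of the $R_i$. Let $T$ be the internal tree extending the Stallings decomposition. Choose vertices $v_i$ of the original tree representing the orbits, with stabilizers $N_i\subset N$.

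\paragraph{Step 1: the vertex groups.} By saturation, $R_i$ lies in an internal subgroup $\hat R_i$ contained in the internal closure of every finitely generated subgroup of $N\cap G$ containing $R_i$. Let $\cG$ be the image in $\mathrm{Aut}(\Lambda)$ of the group of internal automorphisms of $N$ which are the identity on $K$ and conjugations on the $\hat R_i$. We check that $\cG$ is large. Dehn twists are provided by Lemma \ref{lem_states}(2).

Let $O$ be an orbifold vertex group, and $\tilde O$ its preimage in $N\cap G$. The centre $M$ of $K\cap G$ is finitely generated, being the centralizer of a finite set in a semihyperbolic group \cite{AB}. Let $O_1\subset O$ be a characteristic finite index subgroup, which is free or an orientable closed surface group, and is contained in the image of $P\cap\tilde O$. Consider the modular elements which are trivial modulo $O_1$, with $q_j\in O_1$, and which preserve the orientation in the closed case. They form a finite index subgroup.

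We want to lift them to automorphisms of $\tilde O$ which are the identity on $K\cap G$, and conjugations by lifts of the $q_j$ to $P$ over the $B_j$. The obstruction is a crossed homomorphism with values in the finitely generated group $H^2(O,\{B_j\};M)$. Its restriction to $O_1$ vanishes: over a free group the extension is a direct product, and over a closed surface the Euler class is preserved. By transfer, the restriction map has finite kernel. So the obstruction takes finitely many values, and vanishes on a finite index subgroup. The lifts extend to $N\cap G$, and then to $N$.

We apply Proposition \ref{prop_short}, and transport all data coming from $G$ by the resulting automorphism of $N$. We may thus assume that each $N_i\cap G$ preserves an $H$-sector. Choose $h_i\in N$ in this sector. It now suffices to find $\alpha$ which is the identity on $K$ and a conjugation on each $N_i$.

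\paragraph{Step 2: a second tree.} Let $L'$ be $H$-adapted and contain the images of the groups $h_i\m(N_i\cap G)h_i$. Let $\cH'$ consist of these images and of the groups $\Sigma_j$ of $L'$. Let $T'_0$ be the tree of the Stallings decomposition, and $T'$ its internal extension. Each $N_i$ is elliptic in $T'$.

Conversely, by Proposition \ref{prop_short}, there is an internal automorphism $\beta$ of $\Lambda$ which is a conjugation on the image of each $N_i$, and sends each vertex group $L'_j$ into a conjugate of $\hat\Lambda_G$. The groups $Q_j$ fix vertices of the original tree, so $\hat\Lambda_G$ preserves the ordinary simplicial tree formed by the vertices of $T$ at finite distance from $v_1$. Its edge stabilizers have order at most $E$, and the members of $\cH'$ are elliptic in $T$. So $\beta(L'_j)$ is elliptic in $T$, and so is $L'_j$.

Thus $T$ and $T'$ are reduced trees in the same internal deformation space. If they are points, there is nothing more to prove. Otherwise this space is irreducible and non-ascending, so they are related by an internal sequence of slides \cite[Theorem 7.2]{GLd}. Slides do not change the set of vertices, so we view $v_i$ as a vertex of $T'$.

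If $N_i/K$ is infinite, it fixes a single vertex, so $h_i\m v_i\in T'_0$. If it is finite, we change $h_i$ so that this holds; then $h_i\m N_ih_i/K\subset L'$. In both cases $N_i\cap G$ preserves the $H$-sector $\sigma_i$ of $h_i$.

\paragraph{Step 3: conjugating inside a vertex group.} \emph{Let $n\in N_i$, and let $F\subset N_i/K$ be a finite group preserving $\sigma_i$ and $n\sigma_i$. Then there is $z\in N_i$ which centralizes $\tilde F$ and sends $n\sigma_i$ to $\sigma_i$.}

We may assume $h_i=1$; write $v=v_i$. The group $\hat\Lambda_H$ acts on the simplicial subtree $\hat\Lambda_H\cdot T'_0$ of $T'$, with the same quotient graph as $\Lambda$. Choose edges of $T'_0$ representing the orbits of edges at $v$. For $y\in\Lambda$, choose $r(y)\in N_i/K$ sending one of these edges to the first edge of $[v,yv]$, with $r(y)=y$ if $yv=v$.

Up to right multiplication by the finite edge groups, $r$ is $N_i$-equivariant. It maps $\hat\Lambda_H$ into itself. For fixed $s\in\hat\Lambda_H$, the element $r(y)\m r(ys)$ takes finitely many values, all in $\hat\Lambda_H$. Indeed, it lies in an edge group unless $y\m v\in[v,sv]$, and this condition confines $y$ to finitely many cosets $N_iu$ with $u\in\hat\Lambda_H$.

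Apply $r$ to the path given by $(*)$. We get an internal sequence $(n_j)$ in $N_i/K$ going from $\hat\Lambda_H$ to $n\hat\Lambda_H$. Its increments lie in a finite subset of $\hat\Lambda_H$, and the maps $f\mapsto n_j\m fn_j$ on $F$ take finitely many values. By Lemma \ref{lem_states}(1), so do the maps on $\tilde F$, modulo $K$. Two terms giving the same map differ on the left by an element of $N_i$ centralizing $\tilde F$. Cutting out loops as in Lemma \ref{lem_chain} yields $z$.

\paragraph{Step 4: sliding.} A \emph{frame} is an internal presentation of $N$ as a graph of groups with vertex groups $N_i$. It assigns to an edge $e$ from $i$ to $j$ an element $t_e=t_{\bar e}\m$ and an edge group $N_e\subset N_i\cap t_eN_jt_e\m$ containing $K$. Its \emph{type} consists of the graph, the groups $N_e$, and the conjugation maps $N_e\to N_j$ defined by the $t_e$. If two frames $(t_e)$, $(t'_e)$ have the same type, there is an internal automorphism $\alpha$ of $N$, equal to the identity on $K$ and to conjugation by some $p_i\in P$ on $N_i$, such that $\alpha(t_e)=p_it'_ep_j\m$.

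A frame is \emph{good} if $t_e\sigma_j=\sigma_i$ for all $e$. The tree $T$ has a frame with all $t_e\in G$, and $t_e=1$ on a maximal subtree. \emph{It suffices to find a good frame of the same type.} Indeed, the sectors $p_i\sigma_i$ then coincide, and this sector is preserved by $\alpha(N\cap G)$.

We use two moves on frames: replacing $t_e$ by $nt_e$ with $n\in N_i$, and replacing $t_e$ by $t_et_{e'}$ when $N_{\bar e}\subset N_{e'}$ (a slide). Their effect on the type only depends on the type. Slides preserve goodness. Consider a move of the first kind on a good frame, and suppose that the old and the new edge group both preserve $\sigma_i$. By Step 3, we can replace $n$ by $zn$ so as to obtain the same new type and a good frame.

Call a frame \emph{normal} if each $N_e$ is contained in an edge group of the chosen frame of $T$ at the same vertex $i$. Such a group $N_e$ preserves $\sigma_i$. In any tree of our sequence of slides, an edge group at $v_i$ fixes two vertices, so it fixes an edge of $T$ at $v_i$. Each of these trees therefore has a normal frame, and these frames are connected by moves through normal frames.

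The tree $T'$ has a good frame coming from $T'_0$, whose edge groups preserve the $\sigma_i$. By the previous remark it has a good normal frame. By Lemma \ref{lem_states}(1), normal frames with a given number of edges have finitely many types, up to multiplying the $t_e$ by elements of $K$. So a \emph{finite} sequence of moves, through normal frames, leads from the type of this good frame to the type of the frame of $T$. Each move can be performed on good frames. This completes the proof. \qed

\section{Linear pieces}\label{sec_lin}

We prove Proposition \ref{prop_local} for $U$ linear, assuming again that $U$ is standard for both forms. We write $P$ additively. Let $N^\circ$ be its centralizer in $N$, and let $\Phi$ be the finite group $N/N^\circ$.

Let $P_0\subset P$ be the smallest direct summand containing the groups $P\cap P_V$, for $V\prec U$. It is standard for both forms. Let $X=P/P_0$, and let $X_G,X_H$ be the images of $P\cap G$ and $P\cap H$. They are ordinary $\Phi$-lattices of the same rank, and $X=X_G\otimes\Z^*=X_H\otimes\Z^*$.

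By Lemma \ref{lem_lin} and the proof of Lemma \ref{lem_gen}, an element of $P$ preserves the $H$-sector of $1$ if and only if its image lies in $X_H$; likewise for $G$. So $X/X_H$ acts simply transitively on the set of $H$-sectors. It is a $\mathbb Q$-vector space, because $\Z^*/\Z$ is. The group $N$ acts affinely on the sectors. The subgroup $N^\circ$ acts by translations, through an equivariant homomorphism $\tau:N^\circ\to X/X_H$.

\begin{proof}[Proof of Assertion 3]
The difference $\sigma-\sigma'\in X/X_H$ is fixed by the image $\Phi_R$ of $R$ in $\Phi$. Divide it by $|\Phi_R|$, lift to $P$, and take the sum of the $\Phi_R$-translates.
\end{proof}

\begin{proof}[Proof of Assertion 2]
Let $V\in\cU$ be as in Lemma \ref{lem_gen}. The group $N^\circ\cap P_V$ preserves some $H$-sector by Lemma \ref{lem_sect}(4), hence all of them. Together with elements of $N\cap G$, it generates the standard group $N\cap P_V$. So $N\cap G_\cU$ preserves $\sigma$.

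Since $P\cap G$ preserves $\sigma$, we have $X_G\subset X_H$. This inclusion is invertible over $\Z^*$, so it has determinant $\pm1$, and $X_G=X_H$. An element of $P$ preserving $\sigma$ thus preserves the $G$-sector of $1$, and belongs to $G_\cU$.
\end{proof}

\begin{proof}[Proof of Assertion 1]
Let $\Xi=\tau(N^\circ\cap G)$, an ordinary $\Phi$-lattice, and let $q=|\Phi|^3$. Consider the equivariant homomorphisms $h:\Xi\to qX$ which lift the inclusion $\Xi\subset X/X_H$. There is one, say $h_0$, by divisibility and averaging. The others are the maps $h_0+u$, with $u\in\mathrm{Hom}_\Phi(\Xi,qX_H)$. Each $h$ defines an equivariant map
\[
\gamma_h=\mathrm{id}-h\circ\tau:X_G\longrightarrow X_H .
\]

\emph{We claim that $\gamma_h$ is an isomorphism for some $h$.} The maps $u\circ\tau$ form a finite index subgroup of the group of equivariant maps $X_G\to X_H$ which vanish on $\ker\tau$. So the set of matrices $\gamma_h$ is defined by equivariance, by prescribed values on a sublattice, and by congruence conditions.

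Whether this set meets $\mathrm{GL}_n(\Z)$ amounts to finitely many orbit problems for a congruence subgroup of $\mathrm{GL}_n(\Z)$, acting rationally on tuples of matrices and vectors. The algorithm of Grunewald and Segal \cite[Algorithm A]{GS} decides such problems. Its input here is finite, so it gives the same answer in the model as in reality. In the model the answer is yes: the internal choice $u=-h_0$ gives the identity of $X$. This proves the claim.

Fix such an $h$. Averaging a section of $P\to X$, we lift $-h\circ\tau$ to an equivariant homomorphism $N^\circ\cap G\to|\Phi|^2P$ which factors through $\tau$. Extend it internally to $N^\circ$. By corestriction, it is the restriction of a cocycle $\chi=|\Phi|\chi_1$, with $\chi_1\in Z^1(N;P)$.

Define $\alpha(n)=\chi(n)n$. This endomorphism is the identity on $N/P$ and on $P_0$, and it induces $\gamma_h\otimes\Z^*$ on $X$. So it is an automorphism. The map $\tau$, hence $\chi_1$, vanishes on $R_i\cap N^\circ$. Since $|\Phi|$ kills the first cohomology of $R_i/(R_i\cap N^\circ)$, the cocycle $\chi$ is a coboundary on $R_i$. In other words, $\alpha$ is conjugation by an element of $P$ on $R_i$.

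Finally, $\alpha(N^\circ\cap G)$ acts trivially on the set of $H$-sectors, by the choice of $\chi$. So $\alpha(N\cap G)$ acts on this rational affine space through a finite group, and has a fixed point.
\end{proof}

This completes the proof of Proposition \ref{prop_local}, hence of Theorems \ref{thm_main} and \ref{thm_forms}.

\end{document}
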